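# Two-soliton collisions for nonintegrable gKdV equations are inelastic at all but finitely many speeds

Claude

*Autonomous unpublished manuscript*

**Abstract.** Martel and Merle proved that a stable soliton of a generalized KdV equation and a much smaller soliton both survive their collision. They asked when the collision is elastic. We answer this for smooth nonlinearities, with no smallness assumption on either soliton. Unless the nonlinearity equals $as^2+bs^3$ on the range of the faster soliton, the collision is inelastic for all but finitely many speeds of the slower one. For an explicit class of nonlinearities, which includes $s^4$, there is no exceptional speed. This proves the conjecture of Martel and Merle that the quartic equation has no pure two-soliton.

## 1. Introduction

We consider
$$u_t+(u_{xx}+f(u))_x=0, \tag{1}$$
where $f\in C^\infty(\mathbb R)$ and $f(s)=a_ps^p+O(s^{p+1})$, with $a_p>0$ and $p\in\{2,3,4\}$. Put $F(s)=\int_0^sf$. The mass $\int u^2$ and the energy $E(u)=\int(\frac12u_x^2-F(u))$ are conserved.

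A soliton is a solution $Q_c(x-ct)$, where $Q_c\in H^1\setminus\{0\}$ is even and $Q_c''+f(Q_c)=cQ_c$. It is *stable* if $\frac d{dc}\int Q_c^2>0$. Let $(0,c_*)$ be the maximal interval of this form on which positive solitons exist. A pair $(Q_{c_1},Q_{c_2})$ is *admissible* if $0<c_2<c_1<c_*$ and both solitons are stable and positive. As in [MM1], we also allow $Q_{c_2}<0$ when $p=3$.

The collision of such a pair is **elastic** if there are a global $H^1$ solution $u$ and continuous functions $\rho_1,\rho_2$ such that, both as $t\to-\infty$ and as $t\to+\infty$,
$$\Big\|u(t)-\sum_{j=1}^2Q_{c_j}(\cdot-\rho_j(t))\Big\|_{H^1}\to0,\qquad|\rho_1(t)-\rho_2(t)|\to\infty. \tag{2}$$

### Previous results

The main theorem of Martel and Merle [MM1, Theorem 1.1] concerns the solution asymptotic to $Q_{c_1}(x-c_1t)+Q_{c_2}(x-c_2t)$ at $-\infty$, for $c_2<c_0(c_1)$. They write it as
$$u(t)=Q_{c_1^+}(\cdot-\rho_1(t))+Q_{c_2^+}(\cdot-\rho_2(t))+w^+(t),$$
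where $w^+$ is small and $\rho_j'\to c_j^+$ as $t\to+\infty$. They show that $d=\lim_{t\to+\infty}\big(2E(w^+)+c_2\int(w^+)^2\big)$ exists and is nonnegative. Their estimates give, with positive constants depending on $c_1,c_2$,
$$c_1^+-c_1\asymp c_2-c_2^+\asymp\liminf_{t\to+\infty}\|w^+\|_{H^1}^2\asymp\limsup_{t\to+\infty}\|w^+\|_{H^1}^2\asymp d. \tag{3}$$
They leave open whether $d>0$ [MM1, Remark 1].

Collisions are elastic for the integrable *Gardner nonlinearities* $as^2+bs^3$, which include KdV and mKdV. To my knowledge, the best inelasticity results for two solitons are the following.

* Muñoz [Mu] proved inelasticity when $f^{(k)}(0)\ne0$ for some $k\ge4$ and $c_2\ll c_1\ll1$.
* For $f=s^4$, Martel and Merle proved it for $c_2/c_1$ near $0$ [MM2], near $1$ [MM3], and in $(\frac34,1)$ [MM4]. In [MM4] they conjecture it for all ratios, and explain why their method does not reach $c_2/c_1\le\frac13$.

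### New results

Fix $c_1\in(0,c_*)$ with $Q_{c_1}$ stable, and let $I=[0,Q_{c_1}(0)]$.

**Theorem A.**

1. *If $f|_I$ is not of the form $as^2+bs^3$, there is a finite set $Z\subset(0,c_1)$ such that every admissible pair $(Q_{c_1},Q_{c_2})$ with $c_2\notin Z$ collides inelastically.*
2. *If $f|_I$ is of this form, every admissible pair $(Q_{c_1},Q_{c_2})$ with $Q_{c_2}>0$ collides elastically.*

Define
$$G(s)=f'(s)-\frac{6f(s)}s+\frac{12F(s)}{s^2}=s^3\Big(\frac{F(s)}{s^3}\Big)'',\qquad\tilde q=G(Q_{c_1}).$$
The function $G$ is smooth and $G(s)=O(s^3)$. Moreover, $\tilde q\equiv0$ exactly when $f|_I$ is a Gardner nonlinearity.

**Theorem B.** *Suppose that $\tilde q\not\equiv0$, and that either $\tilde q\le0$, or*
$$\tilde q\ge0\quad\text{and}\quad\int_0^\infty\tilde q(y)\sinh(\sqrt{c_1}\,y)\,dy\le\sqrt{c_1}.$$
*Then one can take $Z=\emptyset$. These hypotheses hold for every $c_1$ if*

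* *$f=a_2s^2+a_3s^3+a_4s^4$ with $a_2,a_3\ge0$ and $a_4\neq0$, or*
* *$f=s^3+a_5s^5$ with $a_5\ne0$.*

**Corollary C (strict form of [MM1, Theorem 1.1]).** *If $f|_I$ is not a Gardner nonlinearity, then for all sufficiently small $c_2$,*
$$c_1^+>c_1,\qquad c_2^+<c_2,\qquad\liminf_{t\to+\infty}\|w^+(t)\|_{H^1}>0.$$

**Corollary D.** *Let $f=s^4$ and let $0<c_2<c_1$ be arbitrary. A solution that is asymptotic in $H^1$, as $t\to-\infty$, to a sum of two solitons with these speeds is not asymptotic, as $t\to+\infty$, to any finite sum of solitons with distinct speeds.*

Unlike [MM1] and [Mu], we assume $f\in C^\infty$. We obtain no quantitative lower bound for $d$, and we do not decide whether $Z$ can always be taken empty.

### Method

The tail of the slow soliton, crossing the fast one, generates a second exponential tail. A solution that is pure at $-\infty$ cannot have this second tail. The idea of comparing tails comes from [MM4].

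For $c_2<c_1/3$ the second tail is hidden under the first. We detect it by expanding the solution to arbitrary exponential order (§§3–4). A Darboux transformation then identifies the obstruction with a reflection coefficient of a third-order operator with potential $\tilde q$ (§5). This transformation is of the Moutard type known for the Sawada–Kotera spectral problem; see [AN]. A Liouville argument, in the style of inverse scattering, shows that the coefficient vanishes identically only if $\tilde q=0$ (§6).

### Quoted facts

We use the $H^1$ Cauchy theory with persistence of regularity ([KPV], [MM5, Remark 3]) and the following three results.

* **(F1)** [We]. If $Q_c$ is stable, then $\mathcal L_c=-\partial^2+c-f'(Q_c)$ is $H^1$-coercive on $\{Q_c,Q_c'\}^\perp$.
* **(F2)** [Ma, Theorem 1 and Remark 2], as stated and used in [MM1]. For an admissible pair and $x_1,x_2\in\mathbb R$, there is a unique $H^1$ solution with $\|u(t)-\sum_jQ_{c_j}(\cdot-c_jt-x_j)\|_{H^1}\to0$ as $t\to+\infty$.
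* **(F3)** [MM5, §2.1]. If $0<c<c_*$, the positive soliton satisfies $(-Q_c'/Q_c)'=(Q_cf(Q_c)-2F(Q_c))/Q_c^2>0$.

## 2. Preliminaries

In §§2–7 we replace $u$ by $u(c_1^{-3/2}t,c_1^{-1/2}x)$ and $f$ by $f/c_1$. Thus $c_1=1$ and $c_2=\kappa^2$ with $0<\kappa<1$. Set
$$Q=Q_1,\quad q_j=f'(Q_{c_j}),\quad\ell=1-\kappa^2,\quad\lambda=\kappa\ell,$$
$$y=x-t,\quad z=x-c_2t=y+\ell t,\quad R_1=Q(y),\quad R_2=Q_{c_2}(z).$$
Let $U$ be the solution in (F2) with $x_1=x_2=0$.

The first lemma is known for pure powers [Ma, MM2]. We give the energy argument for general $f$.

**Lemma 1.** *If (2) holds as $t\to+\infty$, then $u$ is a space-time translate of $U$.*

*Proof.* By standard modulation, after changing $\rho_j$ by $o(1)$, the remainder $\varepsilon=u-\sum Q_{c_j}(\cdot-\rho_j)$ is orthogonal to each $Q_{c_j}'(\cdot-\rho_j)$, and
$$|\rho_j'-c_j|\le C\|\varepsilon\|_{H^1}+Ce^{-\epsilon|\rho_1-\rho_2|}$$
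for some $\epsilon>0$. In particular $\rho_j/t\to c_j$. It suffices to show that $N(t)=\sup_{s\ge t}\|\varepsilon(s)\|_{H^1}^2$ decays exponentially, for then $\rho_j-c_jt$ converges and (F2) applies. We write $\mathcal R$ for any bound of the form $o(1)N(t)+Ce^{-\epsilon t}$.

Choose smooth $\phi_1,\phi_2$ with $\phi_1^2+\phi_2^2=1$, where $\phi_1$ is nondecreasing, vanishes near $(-\infty,c_2]$, and equals $1$ near $[1,\infty)$. Put
$$u_j=\phi_j(x/t)u,\qquad m_j=\int u_j^2-\int Q_{c_j}^2,\qquad e_j=E(u_j)-E(Q_{c_j}).$$
Then $m_j,e_j\to0$. In the transition zone, $u\to0$ uniformly and its squared $H^1$ norm is at most $2N+Ce^{-\epsilon t}$. Hence $E(u_j)$ differs from $\int\phi_j^2(\frac12u_x^2-F(u))$ by at most $\mathcal R$. The conservation laws give
$$m_1+m_2=0,\qquad|e_1+e_2|\le\mathcal R. \tag{4}$$

For $\psi=\phi_1^2(x/t)$ and smooth solutions,
$$\frac d{dt}\int u^2\psi=\int(-3u_x^2+2uf-2F)\psi_x+u^2(\psi_t+\psi_{xxx}),$$
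$$\frac d{dt}\int(\tfrac12u_x^2-F)\psi=\int\big(f'u_x^2-u_{xx}^2-\tfrac12(u_{xx}+f)^2\big)\psi_x+(\tfrac12u_x^2-F)\psi_t+\tfrac12u_x^2\psi_{xxx}.$$
We have $-\psi_x\le\psi_t\le-c_2\psi_x\le0$, and $u$ is small where $\psi_x\ne0$. So the derivatives of $\int u^2\psi$ and of $\int(\frac12u_x^2-F+\frac{c_2}4u^2)\psi$ are at most $Ct^{-3}(N+e^{-\epsilon t})$. The integrated inequalities extend to $H^1$ solutions by approximation. Integrating over $[t,\infty)$ and using (4), we get
$$m_2\le\mathcal R,\qquad e_2+\tfrac{c_2}4m_2\le\mathcal R. \tag{5}$$

On the other hand, (F1) and Taylor expansion give
$$e_j+\tfrac{c_j}2m_j\ge C^{-1}\|\phi_j\varepsilon\|_{H^1}^2-Cm_j^2-\mathcal R. \tag{6}$$
Since $m_2\to0$, (5) and (6) with $j=2$ imply $|m_2|+|e_2|+\|\phi_2\varepsilon\|_{H^1}^2\le\mathcal R$. Then (4) and (6) with $j=1$ imply $\|\phi_1\varepsilon\|_{H^1}^2\le\mathcal R$. Taking suprema in time gives $N\le o(1)N+Ce^{-\epsilon t}$. ∎

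**Lemma 2.** *Let $r\in L^\infty([t_0,t_1];H^2)$ solve $r_t+(r_{xx}+mr)_x=S$, where $|m|+|m_x|\le K$. There is $C=C(K)$ such that, for $0\le\theta\le1$,*
$$\|e^{\theta x}r(t_1)\|_{L^2}\le e^{C(t_1-t_0)}\|e^{\theta x}r(t_0)\|_{L^2}+\int_{t_0}^{t_1}e^{C(t_1-s)}\|e^{\theta x}S(s)\|_{L^2}\,ds.$$
*The same estimate holds backward in time with the weight $e^{-\theta x}$.*

*Proof.* The weight $\phi=e^{2\theta x}/(1+\epsilon e^{2\theta x})$ satisfies $0\le\phi'\le2\phi$ and $|\phi'''|\le C\phi$. We have
$$\frac d{dt}\int r^2\phi=-3\int r_x^2\phi'+\int r^2(\phi'''+m\phi'-m_x\phi)+2\int Sr\phi.$$
Apply Gronwall's lemma and let $\epsilon\to0$. For the backward estimate, reflect $(t,x)\mapsto(-t,-x)$. ∎

## 3. Expansion of $U$ to arbitrary exponential order

### 3.1. Profiles

We use the following elementary fact.

**(E)** If a finite sum $\sum t^ke^{-\sigma t}v_{k,\sigma}$, with coefficients in a normed space, is $O(e^{-mt})$ as $t\to+\infty$, then $v_{k,\sigma}=0$ whenever $\operatorname{Re}\sigma<m$.

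Indeed, the operators $v\mapsto v(\cdot+h)-e^{-\sigma h}v$ preserve the bound. For generic $h$, products of them isolate the top coefficient belonging to any chosen exponent.

Let $\mathcal P$ be the algebra of smooth $g:\mathbb R\to\mathbb C$ with the following property. At each end $\pm\infty$, and for every $M$, there is a finite linear combination $g_M$ of functions $y^ke^{-a|y|}$, with $k\in\mathbb N_0$ and $a\in\mathbb C$, such that $g-g_M$ and all its derivatives are $O(e^{-M|y|})$.

By (E), these expansions are unique. The numbers $a$ that occur are the *exponents* of $g$. The *order* $o_\pm(g)\in(-\infty,\infty]$ is their least real part at $\pm\infty$. Differentiation does not decrease orders, and $o_\pm(gh)\ge o_\pm(g)+o_\pm(h)$.

Separating variables in $(Q_c')^2=cQ_c^2-2F(Q_c)$ shows that, for large $|y|$, $Q_c$ is a smooth function of $e^{-\sqrt c|y|}$ with a simple zero at $0$. So every smooth function of $Q_c$ lies in $\mathcal P$ and expands in nonnegative integer powers of $e^{-\sqrt c|y|}$. In particular, for some $A\ne0$,
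$$Q_{c_2}(z)=Ae^{-\kappa z}+O(e^{-2\kappa z})\qquad(z\to+\infty).$$

Fix a smooth function $\eta$ with $\eta=0$ on $(-\infty,0]$ and $\eta=1$ on $[1,\infty)$. Put
$$T_{j,\sigma}v=v'''-c_jv'+(q_jv)'-\sigma v.$$

**Lemma 3.** *Let $\operatorname{Re}\sigma>0$, and let $r>\sqrt{c_j}$ solve $r^3-c_jr=\operatorname{Re}\sigma$. For each $g\in\mathcal P$ there is $v\in\mathcal P$ such that $T_{j,\sigma}v=g$ and*

* *$o_-(v)\ge\min(o_-(g),r)$;*
* *$o_+(v)\ge o_+(g)$ or $o_+(v)>0$.*

*Proof.* Write $T=T_{j,\sigma}$, and let $T^0$ be its constant coefficient part. For each $a$, $T^0$ maps the space of polynomials times $e^{ay}$ onto itself. Also, $T-T^0$ raises orders by at least $\sqrt{c_j}$. We can therefore subtract from $g$ finitely many terms $T(C\eta(\pm y)y^ke^{-a|y|})$, with $\operatorname{Re}a\ge o_\pm(g)$, and reduce to the case $o_\pm(g)>0$.

The operator $T:H^3\to L^2$ is a compact perturbation of the invertible operator $T^0$. Suppose $Tv=0$, that is, $(\mathcal L_{c_j}v)'=-\sigma v$. Pairing with $Q_{c_j}$ gives $v\perp Q_{c_j}$. Pairing with $\mathcal L_{c_j}v$ and taking real parts gives $\langle\mathcal L_{c_j}v,v\rangle=0$. By (F1), $v\in\mathbb CQ_{c_j}'$, and then $\sigma v=0$. So $T$ is invertible, and $v=T^{-1}g$ is bounded with all its derivatives.

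Now apply variation of constants to $T^0v=g-(q_jv)'$ on each half-line. An expansion of $v$ with remainder $O(e^{-m|y|})$ yields one with remainder $O(e^{-(m+\sqrt{c_j}/2)|y|})$. Starting from $m=0$, we obtain $v\in\mathcal P$.

If $o_\pm(v)<o_\pm(g)$, the leading terms of $v$ are annihilated by $T^0$. They therefore involve only $e^{ay}$ with $a^3-c_ja=\sigma$. No such $a$ is imaginary, and $\operatorname{Re}a>0$ implies $\operatorname{Re}a\ge r$, because
$$\operatorname{Re}\sigma=(\operatorname{Re}a)^3-c_j\operatorname{Re}a-3(\operatorname{Re}a)(\operatorname{Im}a)^2.$$
Since $v$ is bounded, both claims follow. ∎

Let $V_0$ be a real solution of $T_{1,\lambda}V_0=-(q_1e^{-\kappa y})'$ given by Lemma 3. Then $o_-(V_0)\ge1-\kappa$ and $o_+(V_0)>0$. The function $V=e^{-\kappa y}+V_0$ satisfies
$$T_{1,\lambda}V=0,\qquad o_-(e^{\kappa y}V-1)\ge1. \tag{7}$$

### 3.2. Interaction terms

For $\alpha\ge1$ and $\beta>0$, let $\mathcal A^{\alpha,\beta}$ be the space of finite sums of products $g(y)h(z)$, considered for $t\geq0$, where $g,h\in\mathcal P$ and
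$$o_-(g)\ge\alpha,\qquad o_+(h)\ge\beta,\qquad o_+(g)+o_+(h)>0,\qquad o_-(g)+o_-(h)\ge1.$$
These spaces are stable under differentiation, conjugation, and multiplication by a smooth function of $R_1$ or of $R_2$. Also,
$$\mathcal A^{\alpha,\beta}\mathcal A^{\alpha',\beta'}\subset\mathcal A^{\alpha+\alpha',\beta+\beta'},\qquad R_1R_2\in\mathcal A^{1,\kappa}.$$

For $J\in\mathcal A^{\alpha,\beta}$, $0<m<\min(\alpha,\beta)$, $0<\theta<1$ and $k\ge0$, we have
$$\|(1+e^{-\theta x})\partial_x^kJ(t)\|_{L^2}\le Ce^{-m\ell t}. \tag{8}$$
To see this, note that $x\ge z\ge y$ and consider three regions.

* If $y\ge0$, then $|gh|\lesssim e^{-ay-bz}=e^{-(a+b)y-b\ell t}$ for some $a,b$ with $a+b>0$ and $b>m$.
* If $y\le0\le z$, then $|gh|\lesssim e^{m'(y-z)}=e^{-m'\ell t}$ for some $m'>m$.
* If $z\le0$, then $|gh|\lesssim e^{ay+bz}=e^{(a+b)z-a\ell t}$ for some $a,b$ with $a+b>\theta$ and $a>m$.

Define
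$$L_jv=v_t+(v_{xx}+f'(R_j)v)_x,\qquad Lv=v_t+\big(v_{xx}+(f'(R_1)+f'(R_2))v\big)_x.$$
Then $L_1(e^{-\sigma t}v(y))=e^{-\sigma t}(T_{1,\sigma}v)(y)$, and likewise for $L_2$ in the variable $z$. Put $\delta=\min(\kappa,1-\kappa)$.

**Lemma 4.** *Let $J\in\mathcal A^{\alpha,\beta}$ with $\beta\le\alpha\le\beta+1$.*

1. *There is $v\in\mathcal A^{\alpha,\beta}$ with $Lv-J\in\mathcal A^{\alpha,\beta+\delta}$.*
2. *There is $v\in\mathcal A^{\alpha,\beta}$ with $Lv-J\in\mathcal A^{\alpha+\delta,\beta}$.*

*Proof.* We may assume $J=g(y)h(z)$.

(1) Expand $h$ at $+\infty$. Modulo $\mathcal A^{\alpha,\beta+\delta}$, $J$ is a finite combination of terms $\eta(z)z^ke^{-bz}g(y)$ with $\operatorname{Re}b\ge o_+(h)$. We have
$$z^ke^{-bz}g(y)=e^{-b\ell t}(y+\ell t)^ke^{-by}g(y).$$
Apply Lemma 3 with $j=1$ and $\sigma=b\ell$, by descending induction on the power of $t$. Here $r>1$. After substituting $t=(z-y)/\ell$, we obtain a solution $v_0=\sum_{i\le k}z^ie^{-bz}g_i(y)$ of $L_1v_0=z^ke^{-bz}g(y)$ with
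$$o_-(g_i)\ge\min(o_-(g),\operatorname{Re}b+1)\ge\alpha,\qquad o_+(g_i)+\operatorname{Re}b>0.$$
Thus $v=\eta(z)v_0\in\mathcal A^{\alpha,\beta}$. The error is $[L_1,\eta(z)]v_0+(q_2(z)v)_x$, which lies in $\mathcal A^{\alpha,\beta+\kappa}$.

(2) Expand $g$ at $-\infty$. Modulo $\mathcal A^{\alpha+\delta,\beta}$, we are left with terms $\eta(-y)y^ke^{ay}h(z)$ with $\operatorname{Re}a\ge o_-(g)\ge1$. Apply Lemma 3 with $j=2$ and $\sigma=a\ell$. Since $\operatorname{Re}\sigma\ge1-c_2$, we have $r\ge1$. We obtain a solution $v_0=\sum_{i\le k}y^ie^{ay}h_i(z)$ of $L_2v_0=y^ke^{ay}h(z)$ with
$$\operatorname{Re}a+o_-(h_i)\ge1,\qquad o_+(h_i)\ge\min(o_+(h),\operatorname{Re}a)\ge\beta.$$
Thus $v=\eta(-y)v_0\in\mathcal A^{\alpha,\beta}$. The error $[L_2,\eta(-y)]v_0+(q_1(y)v)_x$ lies in $\mathcal A^{\alpha+1,\beta}$. ∎

**Proposition 5.** *Let $0<\theta<1$ and let $M$ be large. There is a real $\tilde w\in\mathcal A^{1,\kappa+\delta}$ such that*
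$$U_M=R_1+R_2+A\eta(z)e^{-\lambda t}V_0(y)+\tilde w$$
*satisfies, for large $t$,*
$$\|U-U_M\|_{H^2}+\|e^{-\theta x}(U-U_M)\|_{L^2}\le C_Me^{-Mt}.$$
*In particular, $e^{-\theta x}(U-R_2)(t)\in L^2$ for large $t$.*

*Proof. Step 1: nonlinear terms.* Let $\mathcal N$ be the space of functions $J$ with $\|(1+e^{-\theta x})\partial_x^kJ\|_{L^2}=O(e^{-Mt})$ for every $k$. By (8), it contains $\mathcal A^{\alpha,\beta}$ when $\alpha$ and $\beta$ are large. For real $w,v\in\mathcal A^{1,\kappa}$ and smooth $\Phi$, we claim that
$$\Phi(R_1,R_2,w,v)\,\mathcal A^{\alpha,\beta}\subset\mathcal A^{\alpha,\beta}+\mathcal N. \tag{9}$$
Apply Taylor's formula to order $K$ in each variable in turn. This writes $\Phi$ as a finite sum of terms $\Phi_1(R_1)\Phi_2(R_2)w^iv^j$, plus smooth multiples of $(R_1R_2)^K$, $w^K$ and $v^K$. Terms of the first kind preserve $\mathcal A^{\alpha,\beta}$. For large $K$, the others map it into $\mathcal N$. This proves (9).

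Let $S(w)$ be the left side of (1) evaluated at $R_1+R_2+w$. Since $f'(0)=0$, there are smooth functions $\Psi_i$ of $(R_1,R_2,w,v)$ such that
$$S(w+v)-S(w)-Lv=\partial_x\big(v\,(R_1R_2\Psi_1+w\Psi_2+v\Psi_3)\big).$$
If $v\in\mathcal A^{\alpha,\beta}\subset\mathcal A^{1,\kappa}$, then (9) gives
$$S(w+v)-S(w)-Lv\in\mathcal A^{\alpha+1,\beta+\kappa}+\mathcal N. \tag{10}$$

*Step 2: iteration.* The function $f(r_1+r_2)-f(r_1)-f(r_2)-f'(r_1)r_2$ is a smooth multiple of $r_1r_2^2$. Hence
$$S(0)-A\eta(z)\,\partial_x(q_1(y)e^{-\kappa z})\in\mathcal A^{1,2\kappa}+\mathcal N.$$
Let $w_1=A\eta(z)e^{-\lambda t}V_0(y)=A\eta(z)e^{-\kappa z}\cdot e^{\kappa y}V_0(y)$, which lies in $\mathcal A^{1,\kappa}$. The equation for $V_0$ and (10) give $S(w_1)\in\mathcal A^{1,\kappa+\delta}+\mathcal N$.

Now apply parts (2) and (1) of Lemma 4 alternately, taking real parts and using (10). The indices of the error run through
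$$(1,\kappa+\delta),\quad(1+\delta,\kappa+\delta),\quad(1+\delta,\kappa+2\delta),\quad\dots$$
and always satisfy $\beta\le\alpha\le\beta+1$. After finitely many steps we have $S(w_1+\tilde w)\in\mathcal N$, with $\tilde w\in\mathcal A^{1,\kappa+\delta}$.

*Step 3: the exact solution.* As in [Ma], solve (1) backward from $u_n(n)=U_M(n)$. Put $r=u_n-U_M$. For $t\ge t_0(M)$ we have $\|U_M\|_{H^3}\le\|Q\|_{H^3}+\|Q_{c_2}\|_{H^3}+1$. Write
$$(f(u_n)-f(U_M))_x=f'(u_n)r_x+(f'(u_n)-f'(U_M))\partial_xU_M.$$
As long as $\|r\|_{H^2}\le1$, the usual energy estimate gives
$$\Big|\frac d{dt}\|r\|_{H^2}\Big|\le C_0\|r\|_{H^2}+C_Me^{-Mt},$$
where $C_0$ is *independent of $M$*. Enlarge $C_0$ so that it also serves as the constant in Lemma 2.

Take $M>C_0$ and $t_0$ large. A continuity argument and Lemma 2 give
$$\|r\|_{H^2}+\|e^{-\theta x}r\|_{L^2}\le C_Me^{-Mt}\qquad\text{on }[t_0,n].$$
For $n'>n$, Lemma 2 also gives $\|u_n(t)-u_{n'}(t)\|_{L^2}\le C_Me^{-Mn+C_0(n-t)}$. So $u_n$ converges in $H^1$, locally uniformly in time, to a solution that obeys the stated bounds. By (F2), this solution is $U$. ∎

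## 4. A necessary condition for elasticity

**Proposition 6.** *If the collision is elastic, there is $C_+>0$ such that $o_+(e^{\kappa y}V-C_+)\ge1$.*

*Proof.* Let $u$ satisfy (2). By Lemma 1 we may translate so that $u=U$. By the same lemma, $u(-t,-x)$ is also a translate of $U$. Proposition 5 and persistence of regularity then give $u\in L^\infty(\mathbb R;H^2)$.

Let $Q_{c_2}(z-z_0)$ be the slow soliton of $u$ at $-\infty$, and fix $0<\theta<1$. The last assertion of Proposition 5, reflected, shows that $e^{\theta x}(u-Q_{c_2}(z-z_0))\in L^2$ at some negative time. Both $u$ and $Q_{c_2}(z-z_0)$ solve (1), so Lemma 2 gives
$$\|e^{\theta x}(u-Q_{c_2}(z-z_0))\|_{L^2}\le Ce^{C_1t}\qquad(t\ge0).$$

Fix $\Lambda\ge1$, and then a large $M\geq\Lambda$. On the moving interval $y=\Lambda t+s$, $0<s<1$, the last estimate and Proposition 5 give
$$\|U_M-Q_{c_2}(z-z_0)\|_{L^2(0<s<1)}=O\big(e^{-(\theta\Lambda-C_1)t}\big). \tag{11}$$
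The constant $C_1$ does not depend on $\Lambda$ or $M$.

Put $C_+=e^{\kappa z_0}$ and $g_0=e^{\kappa y}V-C_+$. For $z\ge1$,
$$U_M-Q_{c_2}(z-z_0)=Q(y)+Ag_0(y)e^{-\kappa z}+\sum_{i\ge1}g_i(y)h_i(z),$$
where the sum is finite, $g_i,h_i\in\mathcal P$, and $o_+(h_i)>\kappa$. Expand every factor sufficiently far at $+\infty$. Up to $O(e^{-Mt})$ on the moving interval, we obtain a finite combination of monomials $y^iz^je^{-ay-bz}$. Those with $b=\kappa$ come only from $g_0$.

On the moving interval, such a monomial has time exponent $\sigma=(a+b)\Lambda+b\ell$. By (11) and (E), the sum of the monomials with a given $\sigma$ vanishes identically if $\operatorname{Re}\sigma<\theta\Lambda-C_1$. Distinct monomials are linearly independent on every open subset of the $(y,z)$-plane, so no cancellation is possible. Hence every exponent $a$ of $g_0$ at $+\infty$ satisfies
$$(\operatorname{Re}a+\kappa)\Lambda+\lambda\ge\theta\Lambda-C_1.$$
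The function $g_0$ is independent of $\Lambda$, $M$ and $\theta$. Letting $\Lambda\to\infty$ and then $\theta\to1$, we get $o_+(V-C_+e^{-\kappa y})\ge1$.

Finally, $T_{1,\lambda}(V-C_+e^{-\kappa y})=-C_+(q_1e^{-\kappa y})'$ has order at least $1+\kappa$ at $+\infty$. So a leading exponent $\mu$ of $V-C_+e^{-\kappa y}$ with $\operatorname{Re}\mu<1+\kappa$ would satisfy $\mu^3-\mu+\lambda=0$. All three roots of this cubic are real and less than $1$; see (12) below. Thus $o_+(V-C_+e^{-\kappa y})\ge1+\kappa$. ∎

## 5. The reflection coefficient

Set
$$P(X)=X^3-X,\qquad\gamma=\sqrt{1-\tfrac34\kappa^2}-\tfrac\kappa2\in(0,1),\qquad\nu=\kappa+\gamma>1.$$
Then
$$\kappa^2+\kappa\gamma+\gamma^2=1,\qquad\lambda=\kappa\gamma\nu,\qquad P(X)+\lambda=(X-\kappa)(X-\gamma)(X+\nu). \tag{12}$$

### 5.1. Jost solutions

Write $D=-d/dy$. For $\mu\in\mathbb C$, consider
$$\chi'''-(1-\tilde q)\chi'=-P(\mu)\chi,\qquad\text{equivalently}\qquad P(D)\chi+\tilde qD\chi=P(\mu)\chi. \tag{13}$$
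Since $G(s)=O(s^3)$, we have $\tilde q\sim\sum_{n\ge3}\tilde q_ne^{-ny}$ at $+\infty$. Equation (13) has the formal solution $e^{-\mu y}\sum h_n(\mu)e^{-ny}$, where $h_0=1$, $h_1=h_2=0$, and
$$n(3\mu^2+3n\mu+n^2-1)\,h_n=-\sum_{k=0}^{n-3}(\mu+k)\tilde q_{n-k}h_k\qquad(n\ge3).$$
The factor on the left is $P(\mu+n)-P(\mu)$. Its zero set $\Pi_n$ consists of two nonreal points with real part $-n/2$. Let $\Pi=\bigcup_{n\ge3}\Pi_n$.

This series is the asymptotic expansion of a unique solution $\chi_\mu=e^{-\mu y}h(y,\mu)$. Indeed, for $|\mu|<R$ the propagator of (13) is bounded by $e^{K_R|y-y'|}$. Truncating the series at $n<N$ leaves an error $O(e^{-(N-R)y})$. For $N>K_R+2R$, we remove this error by integrating the propagator from $+\infty$. A solution that decays faster than $e^{-K_Ry}$ vanishes, which gives uniqueness and independence of $N$.

On $|\mu|<R$, the construction becomes holomorphic after multiplication by the common denominator of $h_0,\dots,h_{N-1}$. So $\mu\mapsto h(\cdot,\mu)$ is meromorphic on $\mathbb C$ with values in $C_b^2([0,\infty))$, and its poles lie in $\Pi$. At a point of $\Pi_n$, the coefficients $h_k$ with $k<n$ are regular. Hence the Laurent coefficients of $h$ of negative index at that point are $O(e^{-ny})$, together with their derivatives.

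For two solutions of (13) with the same value of $P(\mu)$, define
$$B(\chi,\xi)=\chi''(y)\xi'(-y)+\chi'(y)\xi''(-y)-P(\mu)\chi(y)\xi(-y).$$
Since $\tilde q$ is even, differentiation shows that $B$ is independent of $y$. Our reflection coefficient is
$$\mathfrak b(\kappa)=B(\chi_\kappa,\chi_\gamma).$$

### 5.2. The Darboux transformation

Put $\tau=1/Q$ and $\varphi=\tau'/\tau=-Q'/Q$. Differentiating $(\tau')^2=\tau^2-2\tau^4F(1/\tau)$ twice gives
$$\tau'''=(1-\tilde q)\tau'. \tag{14}$$

**Proposition 7.** *If the collision is elastic, then $\mathfrak b(\kappa)=0$.*

*Proof.* Let $W=\lambda^{-1}(V''+(q_1-1)V)$. By (7), $W'=V$ and $W'''+(q_1-1)W'=\lambda W$. Define
$$\zeta=\frac{2(Q''W'-Q'W'')}Q=2\varphi W''+2(\varphi^2-\varphi')W',\qquad\chi=\lambda W+\zeta.$$
Since $Q'''=(1-q_1)Q'$, we have $(Q\zeta)'=-2\lambda Q'W$. Equivalently,
$$\zeta'=\varphi(\chi+\lambda W).$$
Hence $\varphi\zeta''-\varphi'\zeta'=\varphi^2(\chi'+\lambda W')$. Substitute $\zeta=\chi-\lambda W$ on the left and multiply by $\tau$. This gives
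$$\tau'\chi''-\tau''\chi'=\tfrac\lambda2\tau\zeta.$$
Differentiating, we obtain
$$\tau'\chi'''-\tau'''\chi'=\tfrac\lambda2\tau'(\zeta+\chi+\lambda W)=\lambda\tau'\chi.$$
By (14), $\chi$ solves (13) with $\mu=\kappa$.

Explicitly,
$$\chi=V''+2\varphi V'+(q_1-1+2Q''/Q)V.$$
At $\pm\infty$ this operator equals $(\partial_y\pm1)^2$, up to coefficients of order at least $1$. Put $C_-=1$. Then (7) and Proposition 6 give
$$o_\pm\big(e^{\kappa y}\chi-C_\pm(1\mp\kappa)^2\big)\ge1. \tag{15}$$

The solution $\chi-C_+(1-\kappa)^2\chi_\kappa$ thus has order greater than $1$ at $+\infty$. A leading exponent would have to be $\kappa$, $\gamma$ or $-\nu$. So this solution has infinite order and vanishes. Therefore $\chi$ is a nonzero multiple of $\chi_\kappa$.

Now evaluate $B(\chi,\chi_\gamma)$ as $y\to-\infty$. By (15),
$$B(\chi,\chi_\gamma)=(1+\kappa)^2(-\kappa^2\gamma-\kappa\gamma^2+\lambda)\,e^{(\gamma-\kappa)y}+o(1).$$
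The coefficient is zero by (12). Since $B$ is constant in $y$, it vanishes. ∎

## 6. Proof of Theorem A(1)

By Proposition 7, it suffices to prove the following.

**Proposition 8.** *If $\mathfrak b$ has infinitely many zeros in $(0,1)$, then $\tilde q\equiv0$.*

*Proof. Step 1: analytic continuation.* The conic
$$\mathcal C=\{(\mu,\mu')\in\mathbb C^2:\mu^2+\mu\mu'+\mu'^2=1\}$$
is a connected Riemann surface, isomorphic to $\mathbb C^*$, and $P(\mu)=P(\mu')$ on it. The function $B(\chi_\mu,\chi_{\mu'})$ is meromorphic on $\mathcal C$. It is holomorphic near the compact arc $\{(\kappa,\gamma):0\le\kappa\le1\}$, because $\Pi$ contains no real point. It has infinitely many zeros on this arc, so it vanishes identically.

*Step 2: $h$ is bounded on $\mathbb R$.* Let $\mu_1=\mu,\mu_2,\mu_3$ be the roots of $P(X)=P(\mu)$. Call $\mu$ *generic* if $\mu_j\ne0$, $\pm\mu_j\notin\Pi$, and $\mu_j-\mu_k\notin\mathbb Z$ for $j\ne k$. This excludes a countable set.

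For generic $\mu$, the functions $\chi^-_{\mu_j}(y)=\chi_{-\mu_j}(-y)$ also solve (13). Expand the constant $B(\chi^-_{\mu_j},\chi_{\mu_k})$ as $y\to-\infty$. All exponents lie in $\mu_k-\mu_j+\mathbb N_0$, so uniqueness of expansions gives
$$B(\chi^-_{\mu_j},\chi_{\mu_k})=-\mu_jP'(\mu_j)\,\delta_{jk}.$$
This matrix is invertible, so the $\chi^-_{\mu_j}$ form a basis of solutions. By Step 1, $B(\chi_\mu,\chi_{\mu_k})=0$ for $k=2,3$. Therefore $\chi_\mu$ is a multiple of $\chi^-_\mu$:
$$h(y,\mu)=\Gamma(\mu)\,h(-y,-\mu),\qquad\Gamma(\mu)=-\frac{B(\chi_\mu,\chi_\mu)}{\mu P'(\mu)}. \tag{16}$$
Since $\Gamma$ is meromorphic, $\mu\mapsto h(\cdot,\mu)$ is meromorphic with values in $C_b^2(\mathbb R)$.

*Step 3: there are no poles.* Suppose $h$ has a pole at $\mu_0\in\Pi_n$, with leading Laurent coefficient $h_*\ne0$. Then $\chi=e^{-\mu_0y}h_*$ solves (13) with $\mu=\mu_0$. The function $h_*$ is bounded on $\mathbb R$ and is $O(e^{-ny})$ at $+\infty$. So $\chi$ and its derivatives are $O(e^{-n|y|/2})$. Moreover,
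$$P(\mu_0)=P(\mu_0+n)=P(-\bar\mu_0)=-\overline{P(\mu_0)},$$
so $P(\mu_0)$ is imaginary.

We now use an analogue of the virial identity of [MM5, §3.1]. By (14),
$$(1-\tilde q)\varphi=\tau'''/\tau=\varphi''+3\varphi\varphi'+\varphi^3.$$
Multiply (13) by $\varphi\bar\chi$, integrate, and take real parts:
$$0=\frac32\int\varphi'|\chi'|^2+\frac12\int(3\varphi\varphi'+\varphi^3)'|\chi|^2=\frac32\int\varphi'\,|\chi'-\varphi\chi|^2.$$
By (F3), $\chi$ is a multiple of $1/Q$. This contradicts its decay. Thus $h(y,\cdot)$ is entire.

*Step 4: large $\mu$.* Let $\mu$ be generic and large. Put $a=\mu_2-\mu$ and $b=\mu_3-\mu$. Each of $|a|$, $|b|$ and $|a-b|$ is asymptotic to $\sqrt3|\mu|$, and
$$D(D-a)(D-b)h=\Phi,\qquad\Phi:=-\tilde q\,(D+\mu)h.$$
By (16), $h'$ and $h''$ tend to zero at both ends. Also $h\to1$ at $+\infty$. Each of the functions
$$D(D-b)h,\qquad D(D-a)h,\qquad(D-a)(D-b)h-ab$$
solves a first-order equation with right side $\Phi$. Integrate the first two from an end at which the exponential kernel has modulus at most $1$, and the third from $+\infty$. All three functions are then bounded by $\|\Phi\|_{L^1}$.

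The difference of the first two is $(a-b)Dh$. The third equals $D(D-b)h-aDh+ab(h-1)$. Consequently,
$$|\mu|^2\|h-1\|_\infty+|\mu|\|h'\|_\infty\le C\|\Phi\|_{L^1}\le C\big(|\mu|\|h\|_\infty+\|h'\|_\infty\big).$$
So $\|h-1\|_\infty\le C/|\mu|$ for large generic $\mu$, and by continuity for all large $\mu$. Liouville's theorem gives $h\equiv1$. Then (13) gives $\tilde q\equiv0$. ∎

## 7. Proof of Theorem B

We show that $\mathfrak b(\kappa)\ne0$ for every $\kappa\in(0,1)$. Let $(\mu,\mu')$ be $(\kappa,\gamma)$ or $(\gamma,\kappa)$. Write
$$D\chi_\mu=\mu e^{-\mu y}n_\mu(y),$$
so that $n_\mu$ is real and $n_\mu(+\infty)=1$. By (12) and (13), the function $\psi=(D-\mu)\chi_\mu$ solves $(D-\mu')(D+\nu)\psi=-\tilde qD\chi_\mu$. It is $O(e^{-3y})$ at $+\infty$, so
$$\psi(y)=-\int_0^\infty\frac{e^{\mu's}-e^{-\nu s}}{\mu'+\nu}\,(\tilde qD\chi_\mu)(y+s)\,ds.$$
Applying $D$, we obtain
$$n_\mu'(y)=\int_0^\infty k_\mu(s)\,(\tilde qn_\mu)(y+s)\,ds,\qquad k_\mu(s)=e^{-\mu s}\,\frac{\mu'e^{\mu's}+\nu e^{-\nu s}}{\mu'+\nu}. \tag{17}$$
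Since $0<\mu'<1<\nu$, we have $0<k_\mu(s)<\cosh s$ for $s>0$.

We claim that $n_\mu>0$ on $[0,\infty)$. Otherwise, let $y_0\ge0$ be its largest zero.

* If $\tilde q\le0$, then (17) gives $n_\mu\ge1$ on $(y_0,\infty)$, a contradiction.
* If $\tilde q\ge0$, then (17) gives $0<n_\mu\le1$ on $(y_0,\infty)$. Integrating (17) leads to the contradiction
$$1=\int_{y_0}^\infty n_\mu'<\int_{y_0}^\infty\tilde q(y)\sinh(y-y_0)\,dy\le1.$$

By (17), it follows that $n_\mu'$ has the sign of $\tilde q$ on $[0,\infty)$, strictly at $0$. Put
$$\bar n_\mu=\chi_\mu(0)=\int_0^\infty\mu e^{-\mu y}n_\mu(y)\,dy.$$
This is an average of $n_\mu$. So it is positive, and $\bar n_\mu-n_\mu(0)$ also has the sign of $\tilde q$. Evaluating $B$ at $y=0$ and using (12), we find
$$\frac{\mathfrak b(\kappa)}{\kappa\gamma}=(n_\kappa n_\gamma)'(0)+\nu\big(\bar n_\kappa\bar n_\gamma-n_\kappa(0)n_\gamma(0)\big).$$
Both terms have the sign of $\tilde q$, and the first is nonzero. Thus $\mathfrak b(\kappa)\ne0$, and Proposition 7 shows that the collision is inelastic.

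It remains to check the two families. For them, $\tilde q=\frac25a_4Q^3$ and $\tilde q=a_5Q^4$ respectively, so we may assume $a_4>0$, respectively $a_5>0$. With $H(s)=2F(s)/s^2$, we have
$$1-\varphi^2=H(Q),\qquad\varphi'=\tfrac12QH'(Q),\qquad H(Q(0))=1.$$

In the first family, $\varphi'\ge\frac12(1-\varphi^2)$, so $\varphi\ge\tanh(y/2)$ for $y\ge0$. Hence $Q\le Q(0)\operatorname{sech}^2(y/2)$ and $\tilde q\le\operatorname{sech}^6(y/2)$.

In the second family, $\varphi'\ge1-\varphi^2$. Hence $Q\le Q(0)\operatorname{sech}y$ and $\tilde q\le3\operatorname{sech}^4y$.

The required bound follows from
$$\int_0^\infty\operatorname{sech}^6(y/2)\sinh y\,dy=\int_0^\infty3\operatorname{sech}^4y\,\sinh y\,dy=1.\qquad∎$$

## 8. The Gardner case and the corollaries

**Proof of Theorem A(2).** Let $f=as^2+bs^3$ on $I$. It suffices to show that the two-soliton of the Gardner equation takes its values in $I$, for then it also solves (1).

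Put $\kappa_j=\sqrt{c_j}$. The positive solitons are given by
$$\frac1{Q_{c_j}(y)}=\frac a{3c_j}+r_j\cosh\kappa_jy,\qquad r_j=\frac{(a^2+\frac92bc_j)^{1/2}}{3c_j}.$$
The classical two-soliton [Wa], written in Hirota's form, is $u=\epsilon^{-1}\partial_x\log(\Delta_+/\Delta_-)$, where $\epsilon^2=-b/2$ and
$$\Delta_\pm=1+E_1^\pm+E_2^\pm+\Big(\frac{\kappa_1-\kappa_2}{\kappa_1+\kappa_2}\Big)^2E_1^\pm E_2^\pm,\qquad E_j^\pm=(a\pm3\epsilon\kappa_j)e^{\kappa_j(x-c_jt)}.$$
For $b=0$ one takes the limit. Multiplying out and translating in $(t,x)$ gives
$$u=\frac{(c_1-c_2)\Theta}{\Theta\Theta_{xx}-\Theta_x^2},\qquad\Theta=\sum_{j=1}^2r_j\cosh\kappa_j(x-c_jt)+\frac a3\Big(\frac1{c_2}-\frac1{c_1}\Big)>0.$$

Let $k=\Theta_x/\Theta$ and $\tau_0=1/Q_{c_1}(0)=r_1+a/(3c_1)$. Using $(c+k^2)\cosh s-2k\sqrt c\sinh s\ge|c-k^2|$, we get
$$\begin{aligned}
\frac{c_1-c_2}u&=\Theta_{xx}-2k\Theta_x+k^2\Theta\\
&\ge r_1(c_1-k^2)+r_2|k^2-c_2|+\frac a3\Big(\frac1{c_2}-\frac1{c_1}\Big)k^2\\
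&=(c_1-c_2)\tau_0+r_2|k^2-c_2|+\Big(\frac a{3c_2}-\tau_0\Big)(k^2-c_2).
\end{aligned}$$
Moreover,
$$c_2\tau_0^2-\tfrac23a\tau_0-\tfrac b2<c_1\tau_0^2-\tfrac23a\tau_0-\tfrac b2=0,$$
which means that $|\tau_0-a/(3c_2)|<r_2$. Hence $0<u\le Q_{c_1}(0)$. ∎

**Proof of Corollary C.** Take $c_2$ smaller than $c_0(c_1)$ and than every element of $Z$. If $d=0$, then (3) gives $c_j^+=c_j$ and $w^+\to0$ in $H^1$. The collision is then elastic, contrary to Theorem A(1). So $d>0$, and (3) gives the result. ∎

**Proof of Corollary D.** By [MM4, §2.3], the conservation of mass, energy and $\int u$ forces any such outgoing sum to consist of two solitons with the same speeds $c_1,c_2$. The collision would then be elastic. For $f=s^4$ every pair is admissible, so this contradicts Theorem B. ∎

## References

[AN] C. Athorne, J. J. C. Nimmo, *On the Moutard transformation for integrable partial differential equations*, Inverse Problems 7 (1991).

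[KPV] C. E. Kenig, G. Ponce, L. Vega, *Well-posedness and scattering results for the generalized Korteweg–de Vries equation via the contraction principle*, Comm. Pure Appl. Math. 46 (1993).

[Ma] Y. Martel, *Asymptotic N-soliton-like solutions of the subcritical and critical generalized Korteweg–de Vries equations*, Amer. J. Math. 127 (2005).

[MM1] Y. Martel, F. Merle, *Stability of two soliton collision for nonintegrable gKdV equations*, Comm. Math. Phys. 286 (2009); arXiv:0709.2677.

[MM2] Y. Martel, F. Merle, *Description of two soliton collision for the quartic gKdV equation*, Ann. of Math. 174 (2011); arXiv:0709.2672.

[MM3] Y. Martel, F. Merle, *Inelastic interaction of nearly equal solitons for the quartic gKdV equation*, Invent. Math. 183 (2011); arXiv:0910.3204.

[MM4] Y. Martel, F. Merle, *On the nonexistence of pure multi-solitons for the quartic gKdV equation*, Int. Math. Res. Not. (2015); arXiv:1409.7876.

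[MM5] Y. Martel, F. Merle, *Asymptotic stability of solitons of the gKdV equations with general nonlinearity*, Math. Ann. 341 (2008); arXiv:0706.1174.

[Mu] C. Muñoz, *On the inelastic 2-soliton collision for gKdV equations with general nonlinearity*, Int. Math. Res. Not. (2010); arXiv:0903.1240.

[Wa] M. Wadati, *Wave propagation in nonlinear lattice I, II*, J. Phys. Soc. Japan 38 (1975).

[We] M. I. Weinstein, *Lyapunov stability of ground states of nonlinear dispersive evolution equations*, Comm. Pure Appl. Math. 39 (1986).
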